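\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[most]{tcolorbox}
\usepackage{hyperref}

\newcommand{\bbr}{\mathbb{R}}
\DeclareMathOperator*{\bbe}{\mathbb{E}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\brac}[1]{\left( #1\right)}
\newcommand{\Find}{\mathrm{Find}}

\newtcolorbox{step}[1]{colback=blue!5!white,colframe=blue!75!black,fonttitle=\bfseries,title={#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Sets free of directed cycles]{Approximation bounds for sets free of directed cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a randomised polynomial-time algorithm which approximates the largest acyclic set of vertices in an $n$-vertex directed graph to within a factor $O(n/2^{c\sqrt{\log n}})$, where $c>0$ is a constant. The same bound holds for the dichromatic number. Known hardness results show that a bound of this shape is best possible, apart from the power of $\log n$, unless NP has randomised quasi-polynomial time algorithms.

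We also show that if there is an acyclic set of linear size, then one of size $n^{1/(\log\log n)^{O(1)}}$ can be found in randomised polynomial time.
\end{abstract}

\maketitle

Given a directed graph $D$ on $n$ vertices, how large a set of vertices spanning no directed cycle can one find efficiently? Such a set is called \emph{acyclic}. (Our digraphs have no loops, but may have cycles of length two.) Acyclic sets are the directed counterpart of independent sets, and the least number of them needed to cover $D$ is the \emph{dichromatic number}, introduced by Neumann-Lara \cite{NL}.

The complement of an acyclic set is a feedback vertex set, and the smallest of these can be approximated to within $O(\log n\log\log n)$ by work of Seymour \cite{Se} and of Even, Naor, Schieber, and Sudan \cite{ENSS}. This helps with our question only when $D$ is very nearly acyclic. In general the question is much harder, as was shown by Lund and Yannakakis \cite{LY}. Returning a single vertex gives an approximation ratio of $n$, and the best ratio that we know of in the literature is $O(n/\log n)$, from Halld\'orsson's algorithm for hereditary properties \cite{Ha}. For the dichromatic number the same ratio is obtained by cutting $D$ into blocks of $\log n$ vertices and colouring each optimally.

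We improve the saving from logarithmic to quasi-polynomial.

\begin{theorem}\label{th-main}
There is a randomised polynomial-time algorithm which, given a digraph on $n$ vertices, finds an acyclic set and a partition into acyclic sets, each of which is optimal to within a factor
\[O\brac{\frac{n}{2^{c\sqrt{\log n}}}},\]
where $c>0$ is an absolute constant.
\end{theorem}

This determines the shape of the answer. Replacing each edge of a graph by a cycle of length two turns independent sets into acyclic sets, so hardness results for graphs apply here too. In particular, a ratio of $n^{1-\epsilon}$ is NP-hard for both problems \cite{Zu}. Moreover, Khot and Ponnuswami \cite{KP} have shown that a ratio of $n/2^{(\log n)^{3/4+\epsilon}}$ is impossible unless NP has randomised quasi-polynomial time algorithms.

Theorem~\ref{th-main} follows quickly from the next statement.

\begin{theorem}\label{th-sparse}
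There is a constant $C>0$ and a randomised polynomial-time algorithm with the following property. Given an integer $t\geq 1$ and a digraph on $n\geq 2^{Ct^2}$ vertices with an acyclic set of size at least $2^{-t}n$, it finds an acyclic set of size $2^t$.
\end{theorem}

The closest earlier work is that of Lovett \cite{Lo}, who brought the method of Kelley and Meka \cite{KM} from additive combinatorics into approximation algorithms. He showed that in an undirected graph on $n\geq 2^{Ct^3}$ vertices with an independent set of size $2^{-t}n$, an independent set of size $2^t$ can be found deterministically in time $n^{O(t)}$. We use his idea of applying the positivity argument of Kelley and Meka to the solution of a semidefinite relaxation. The further difficulty for digraphs is that a cycle may be arbitrarily long, so acyclicity cannot be expressed by forbidding sets of bounded size.

\subsection*{Acyclic sets of linear size}
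When $t$ is fixed we can go well beyond the size $2^{c\sqrt{\log n}}$ which Theorem~\ref{th-sparse} provides.

\begin{theorem}\label{th-dense}
There is a constant $C>0$ and a randomised polynomial-time algorithm with the following property. Given an integer $t\geq 1$ and a digraph on $n\geq C$ vertices with an acyclic set of size at least $2^{-t}n$, it finds an acyclic set of size at least
\[\tfrac12\, n^{1/(t^2(\log\log n)^C)}.\]
\end{theorem}

Under the same hypothesis, the ratio $O(n/\log n)$ guarantees only a set of logarithmic size. Sets of polynomial size can be found under the stronger promise that the dichromatic number is bounded \cite{CGKNT}.

Section~\ref{sec-sketch} describes the argument informally, and Section~\ref{sec-key} collects the lemmas common to both of its halves. Section~\ref{sec-split} contains the iterative step for Theorem~\ref{th-sparse}, and Section~\ref{sec-cycles} the ingredients of Theorem~\ref{th-dense}. The three theorems are deduced in Section~\ref{sec-deduce}.

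\subsection*{Improvements}
We do not close the gap between the exponent $1/2$ in Theorem~\ref{th-main} and the exponent $3/4$ in \cite{KP}. Nor do we know whether the power of $\log\log n$ can be removed from Theorem~\ref{th-dense}. It appears because we must destroy all cycles of length up to about $2\log\log n$. The proof gives the power $64$, which we have not tried to optimise.

\subsection*{Notational conventions}
Logarithms are to base $2$. The algorithms in the theorems above succeed with probability at least $1/2$. Their output can be checked, so this can be amplified by repetition. We write $X\ll Y$ for $X=O(Y)$, and all implied constants are absolute.

For a non-empty set $U$ of vertices, $a(U)$ is the size of the largest acyclic subset of $U$, and $\alpha(U)=a(U)/\abs{U}$. Throughout, $p\geq 2$ is an even integer and $\epsilon$ is the reciprocal of a large integer. We put
\[r=p/\epsilon,\qquad \ell=2r,\qquad\textrm{and}\qquad \Phi(U)=\abs{U}\,\alpha(U)^{\ell}.\]

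Norms $\norm{\cdot}_q$ are taken with respect to the uniform probability measure unless another measure is named. If $f:A\to\bbr$ and $Z\subseteq A$ is non-empty, then
\[[f]_Z=\brac{\frac{\abs{Z}}{\abs{A}}}^{1/\ell}\bbe_{y\in Z}f(y)\qquad\textrm{and}\qquad N(f)=\max_{Z}\,[f]_Z.\]
A maximising set $Z$ can be found by sorting the values of $f$.

For non-empty $S\subseteq A$ let $\mu_S=\frac{\abs{A}}{\abs{S}}1_S$. We call $Z\subseteq A$ an \emph{increment} for $S$ if $[\mu_S]_Z>1+\epsilon$. Writing $d(Z)=\abs{S\cap Z}/\abs{Z}$, an increment satisfies
\begin{equation}\label{eq-inc}
d(Z)>(1+\epsilon)d(A)\qquad\textrm{and}\qquad \abs{Z}\,d(Z)^\ell>(1+\epsilon)^\ell\abs{A}\,d(A)^\ell.
\end{equation}
Finally, for $m:\Omega\to\bbr$ and symmetric $X:\Omega^2\to\bbr$, we write
\[\mathcal{M}(m,X)=\begin{pmatrix}1&m^T\\ m&X\end{pmatrix}.\]
This matrix is positive semidefinite when $X=m\otimes m$.

\section{Sketch of the argument}\label{sec-sketch}

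There is a large acyclic set which the algorithm cannot see. We try repeatedly to pass to a subset on which this hidden set is denser, using $\Phi$ to weigh the gain in density against the loss in size. When this is no longer possible we obtain information about the digraph itself. The first three steps below give Theorem~\ref{th-sparse}, and the fourth replaces the third in the proof of Theorem~\ref{th-dense}.

\begin{step}{1 : Unbalancing}
If $\mathcal{M}(m,X)$ is positive semidefinite, $m\approx 1$, and $\norm{X}_r$ is not much more than $1$, then $X$ is not much less than $1$ outside a proportion $2^{-p}$ of its entries.
\end{step}

This is the positivity argument of Kelley and Meka \cite{KM}, called unbalancing by Bloom and Sisask \cite[Lemma 7]{BS}. Versions for matrices appear in \cite{KLM} and \cite{Lo}. For us it is important that the exceptional proportion is exponentially small in $p$ while $r$ is only linear in $p$.

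\begin{step}{2 : Finding an increment}
Suppose that a bipartite graph has no edges between hidden sets $S$ and $T$, each of density at least $\beta$. Then we can either make the graph very sparse by deleting a few vertices, or sample an increment for $S$ or $T$ with probability $\gg\beta^2$.
\end{step}

We look for a matrix as in Step 1 which vanishes on the edges. If there is one, then there are few edges. If there is not, then the inequalities which defeated our search must also fail for the matrix built from $S$ and $T$, and this exhibits an increment. The probability of success does not depend on $n$, which is what keeps the iteration within polynomial time.

\begin{step}{3 : Splitting the ordering}
We can either double the density of the hidden acyclic set, or find sets $A$ and $B$, both containing dense acyclic sets, with very few arcs from $B$ to $A$.
\end{step}

An acyclic set can be ordered so that all arcs point forwards. There are then no arcs from its second half to its first half, and Step 2 applies. Given $A$ and $B$, we recursively find an acyclic set in $B$, delete its out-neighbours from $A$, and find another in what remains. Their union is acyclic and twice as large. This use of sparse pairs goes back to Erd\H{o}s and Hajnal \cite{EH}. A doubling costs only a constant factor in density, so with $p$ of order $t$ the whole process loses a factor $2^{O(t^2)}$ in size.

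\begin{step}{4 : Short cycles and long cycles}
Steps 1 and 2, applied to tuples, produce a large set with no short cycles. A digraph on $m$ vertices with no cycle shorter than about $2\log\log m$ has an acyclic set of size $\sqrt m$.
\end{step}

The second assertion is proved by growing balls around a vertex, in the manner of Seymour \cite{Se}. It makes no use of the hidden set.

\section{The key lemmas}\label{sec-key}

\subsection{Unbalancing}
The following form of Step 1 tolerates a small error in the positivity assumption.

\begin{lemma}\label{lem-unb}
Let $\epsilon\leq\eta<10^{-3}$, and let $\mu$ be a measure of total mass at most $1$ on a finite set $\Omega$. Suppose that every eigenvalue of $\mathcal{M}(m,X)$ is at least $-\eta$, and that $\norm{X}_r\leq 1+\eta$ with respect to $\mu\times\mu$. If $\Omega'=\{x: m(x)\geq 1-\eta\}$, then
\[(\mu\times\mu)\{(x,y)\in \Omega'\times\Omega' : X(x,y)<1-600\eta\}\leq 2^{-p}.\]
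\end{lemma}
\begin{proof}
Let $X'=X+\eta I$, let $m'=m/\sqrt{1+\eta}$, and let $\theta=2\eta$. Taking a Schur complement in $\mathcal{M}(m,X)+\eta I$ shows that $X'-m'\otimes m'$ is positive semidefinite. Also $\norm{X'}_r\leq 1+\theta$, and $m'\geq 1-\theta$ on $\Omega'$. The matrix
\[M(x,y)=\frac{X'(x,y)}{m'(x)m'(y)}-1\qquad (x,y\in\Omega')\]
is therefore positive semidefinite, and by the Schur product theorem so are its entrywise powers. Hence $\int M^j\geq 0$ for every $j\geq 0$, where integrals are over $\Omega'\times\Omega'$.

Let $q=\lceil p/\theta\rceil$, so that $p\leq q\leq r$. Keeping a single term of the binomial expansion,
\[\binom{q}{p}\int M^p\leq \int(1+M)^q\leq \brac{\frac{1+\theta}{(1-\theta)^2}}^q\leq e^{4\theta q}\leq e^{5p}.\]
As $\binom qp\geq\theta^{-p}$, we have $\int M^p\leq (e^5\theta)^p$. Since $p$ is even, Markov's inequality gives $\abs{M}\leq 2e^5\theta\leq 297\theta$ outside a set of measure $2^{-p}$. Wherever this bound holds,
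\[X\geq (1-\theta)^2(1-297\theta)-\eta\geq 1-600\eta.\qedhere\]
\end{proof}

We will verify the moment hypothesis by testing averages over sets.

\begin{lemma}\label{lem-weak}
If $f:A\to\bbr$ satisfies $f\geq-2\epsilon$ and $N(f)\leq K$, where $K\geq 0$, then
\[\norm{f}_r\leq (1+\epsilon)(K+4\epsilon).\]
\end{lemma}
\begin{proof}
Let $K'=K+4\epsilon$. Since $\abs{f}\leq f+4\epsilon$ we have $N(\abs{f})\leq K'$. It follows that, for $\lambda>0$, the set where $\abs{f}>\lambda$ has density at most $(K'/\lambda)^{2r}$. Thus
\[\norm{f}_r^r\leq (K')^r+\int_{K'}^\infty r\lambda^{r-1}(K'/\lambda)^{2r}\,\mathrm{d}\lambda=2(K')^r,\]
and $2^{1/r}\leq 2^\epsilon\leq 1+\epsilon$.
\end{proof}

\subsection{Solving or refuting a system of inequalities}
Step 2 uses the classical relaxation method \cite{Ag,MS}, with the analysis familiar from online gradient descent \cite{Zi}.

\begin{lemma}\label{lem-relax}
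Let $R\geq 1$, and let $\mathcal{L}$ be a family of affine functions on a Euclidean space, all with gradient of length at most $3$. Suppose that an oracle, given a point $Y$, either returns some $\Lambda\in\mathcal{L}$ with $\Lambda(Y)\geq\epsilon$ or correctly reports that $\Lambda(Y)\leq 2\epsilon$ for all $\Lambda\in\mathcal{L}$. With at most $J=\lceil 18R^2/\epsilon^2\rceil$ queries we can find either
\begin{enumerate}
\item a point $Y$ with $\Lambda(Y)\leq 2\epsilon$ for all $\Lambda\in\mathcal{L}$, or
\item $\Lambda_1,\ldots,\Lambda_J\in\mathcal{L}$ such that $\bbe_{j}\Lambda_j(Y^*)\geq\epsilon/4$ for every point $Y^*$ of length at most $R$.
\end{enumerate}
\end{lemma}

Appendix~\ref{app-relax} contains the proof, together with the implementation of the oracle in our two applications. We describe members of $\mathcal{L}$ by the inequalities $\Lambda\leq 0$ that they represent. A requirement that $\mathcal{M}$ be positive semidefinite stands for all the functions $-v^T\mathcal{M}v$ with $v$ of length at most $1$.

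\section{Splitting an ordering}\label{sec-split}

In this section we carry out Steps 2 and 3. Here $\epsilon$ is a sufficiently small absolute constant, so that $\ell\ll p$. Procedures are allowed to fail without output, and running times are polynomial in $p$ and the number of vertices.

Call a pair $(A,B)$ of non-empty sets of vertices \emph{sparse} if, for every $y\in B$, there are at most $2^{6-p}\abs{A}$ vertices $x\in A$ such that $x=y$ or $y\to x$.

\begin{proposition}\label{prop-split}
There is a constant $C>0$ and a randomised polynomial-time procedure which, given a set $U$ of vertices, may return a non-empty $Z\subseteq U$ or a sparse pair $(A,B)$ of subsets of $U$. If $a(U)\geq 2$ and $\alpha(U)\geq\beta$, then with probability at least $(\beta/2)^C$ it returns either
\begin{enumerate}
\item a set $Z$ with $\alpha(Z)\geq 2\alpha(U)$ and $\Phi(Z)\geq\Phi(U)$, or
\item a sparse pair with $\alpha(A),\alpha(B)\geq\alpha(U)/6$ and $\Phi(A),\Phi(B)\geq 6^{-\ell}\Phi(U)$.
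\end{enumerate}
\end{proposition}

We obtain this from boundedly many applications of a statement about bipartite graphs.

\begin{proposition}\label{prop-bip}
There is a constant $c>0$ and a randomised polynomial-time procedure which, given non-empty sets $A,B$ and $W\subseteq A\times B$, may return either a non-empty subset $Z$ of a specified one of $A$ and $B$, or non-empty sets $A'\subseteq A$ and $B'\subseteq B$ such that each $y\in B'$ has at most $2^{6-p}\abs{A'}$ neighbours in $A'$ under $W$.

Suppose that $S\subseteq A$ and $T\subseteq B$ have density at least $\beta$, and that $S\times T$ is disjoint from $W$. Then with probability at least $c\beta^2$ the procedure returns either
\begin{enumerate}
\item an increment $Z\subseteq A$ for $S$, or an increment $Z\subseteq B$ for $T$, or
\item sets $A',B'$ with $\abs{S\cap A'}\geq\abs{S}/2$ and $\abs{T\cap B'}\geq\abs{T}/2$.
\end{enumerate}
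\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop-split} assuming Proposition~\ref{prop-bip}]
Fix a constant $L$ with $(1+\epsilon)^L\geq 6$. Begin with $A=B=U$, and apply Proposition~\ref{prop-bip} with
\[W=\{(x,y)\in A\times B: x=y\textrm{ or }y\to x\}.\]
If a pair is produced then it is sparse, and we return it. If a set $Z$ is produced then we replace the corresponding side by $Z$ and repeat. As soon as one side has been replaced $L$ times we return that side. There are at most $2L$ rounds.

For the analysis, order a largest acyclic subset of $U$ so that all its arcs point forwards. Cut it into an initial segment $S$ and a final segment $T$, each of size at least $a(U)/3$. Then $S\times T$ is disjoint from $W$ in every round. Call a round successful if one of the two conclusions of Proposition~\ref{prop-bip} holds for $S\cap A$ and $T\cap B$. Increments only increase density, so all the rounds are successful with probability at least $(c\beta^2/9)^{2L}$. Suppose that they are.

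Let $d(A)=\abs{S\cap A}/\abs{A}$. At the start
\begin{equation}\label{eq-start}
d(A)\geq\alpha(U)/3\qquad\textrm{and}\qquad \abs{A}\,d(A)^\ell\geq 3^{-\ell}\Phi(U).
\end{equation}
By \eqref{eq-inc}, each replacement of $A$ multiplies the two left-hand sides by at least $1+\epsilon$ and $(1+\epsilon)^\ell$ respectively. Since $\alpha(A)\geq d(A)$, after $L$ replacements $A$ satisfies (1). The same is true of $B$.

If instead a pair $(A',B')$ is returned, then \eqref{eq-start} still holds for the current $A$. The set $A'$ is no larger than $A$ and contains half of $S\cap A$, so $\alpha(A')\geq\alpha(U)/6$ and
\[\Phi(A')\geq \abs{S\cap A'}^\ell\abs{A'}^{1-\ell}\geq 2^{-\ell}\abs{A}\,d(A)^\ell\geq 6^{-\ell}\Phi(U).\]
The same bounds hold for $B'$, which gives (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-bip}]
Let $n=\max(\abs{A},\abs{B})$. Let $\Omega$ be the disjoint union of $A$ and $B$, and let $\mu$ spread mass $1/2$ uniformly over each side. If $Z$ is a subset of one side, then $[f]_Z$ is understood relative to that side.

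We apply Lemma~\ref{lem-relax}, with $R=4n^2$, in the space of pairs $(m,X)$, where $m:\Omega\to\bbr$ and $X:\Omega^2\to\bbr$ is symmetric. Length is the square root of the sum of the squares of all entries. The family $\mathcal{L}$ consists of the \emph{constraints}
\begin{gather*}
\mathcal{M}(m,X)\textrm{ is positive semidefinite},\qquad m\geq 0,\qquad X\geq 0,\\
X\leq 0\textrm{ on }W,\qquad \bbe_{A}m\geq 1,\qquad \bbe_B m\geq 1,
\end{gather*}
and the \emph{tests}
\begin{equation}\label{eq-tests}
[m]_Z-(1+\epsilon)\qquad\textrm{and}\qquad \sum_{x\in\Gamma}\mu(x)\Big([X(x,\cdot)]_{Z_x}-(1+\epsilon)m(x)\Big).
\end{equation}
Here $\Gamma\subseteq\Omega$ is arbitrary, and each of $Z$ and the $Z_x$ is a non-empty subset of one side. All gradients have length at most $3$.

Suppose first that we obtain a list $\Lambda_1,\ldots,\Lambda_J$. Choose $j$ uniformly at random. If $\Lambda_j$ is a test of the first kind, return its set $Z$. If it is a test of the second kind, choose $x$ according to $\mu$ and return $Z_x$, provided that $x\in\Gamma$. In all other cases we fail.

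Let $F$ equal $\mu_S$ on $A$ and $\mu_T$ on $B$. The point $Y^*=(F,F\otimes F)$ satisfies all the constraints, and has length at most $R$ since $\sum_xF(x)^2\leq 2n^2$. At this point the tests take the values
\[[F]_Z-(1+\epsilon)\qquad\textrm{and}\qquad\sum_{x\in\Gamma}\mu(x)F(x)\big([F]_{Z_x}-(1+\epsilon)\big).\]
Only increments contribute positively, and $0\leq F\leq\beta^{-1}$. Therefore
\[\epsilon/4\leq\bbe_j\Lambda_j(Y^*)\leq\beta^{-2}\,\mathbb{P}(\textrm{we return an increment}),\]
as required.

Suppose now that we obtain $(m,X)$ at which every member of $\mathcal{L}$ is at most $2\epsilon$. Lemma~\ref{lem-weak}, applied on each side, gives $\norm{m}_2\leq\norm{m}_r\leq 1+O(\epsilon)$ with respect to $\mu$. As $m$ has mean at least $1-2\epsilon$, it follows that $\norm{m-1}_2^2\ll\epsilon$. Let $N_x$ be the maximum of $[X(x,\cdot)]_Z$ over subsets $Z$ of either side. The second test in \eqref{eq-tests} shows that
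\[\sum_x\mu(x)\max\big(N_x-(1+\epsilon)m(x),0\big)\leq 2\epsilon.\]
Put $\eta=\epsilon^{1/3}$. By the inequalities of Chebyshev and Markov, the set
\[\Omega_1=\{x:\abs{m(x)-1}\leq\eta/4\textrm{ and }N_x\leq 1+\eta/2\}\]
has measure $1-O(\eta)\geq 15/16$. For $x\in\Omega_1$, Lemma~\ref{lem-weak} gives $\norm{X(x,\cdot)}_r\leq 1+\eta$. We may therefore apply Lemma~\ref{lem-unb} to the restrictions of $m$, $X$, and $\mu$ to $\Omega_1$. Since $X\leq 2\epsilon<1-600\eta$ on $W$, we conclude that
\[\abs{W\cap(\Omega_1\times\Omega_1)}\leq 2^{2-p}\abs{A}\abs{B}.\]

Let $A'=A\cap\Omega_1$, and let $B'$ consist of those $y\in B\cap\Omega_1$ with at most $2^{5-p}\abs{A}$ neighbours in $A'$. Then $\abs{A'}\geq\frac78\abs{A}$ and $\abs{B'}\geq\frac34\abs{B}$, and the required bound on degrees holds. We return one of
\[(A',B'),\qquad A\setminus A',\qquad B\setminus B',\]
each with probability $1/3$, failing if the chosen set is empty. If $A'$ contains less than half of $S$, then $Z=A\setminus A'$ has some density $u\in(0,1/4]$ in $A$, and
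\[[\mu_S]_Z>\tfrac12u^{1/\ell-1}\geq 2\cdot4^{-1/\ell}>1+\epsilon.\]
The same reasoning applies to $B'$ and $T$. Hence at least one of the three outputs satisfies (1) or (2).
\end{proof}

\section{Short cycles and long cycles}\label{sec-cycles}

We turn to Step 4. Let $g\geq 2$ be a power of two. In this section $\epsilon=c_0g^{-30}$, where $c_0$ is the reciprocal of a sufficiently large integer constant. Call a tuple of vertices \emph{cyclic} if the set of its entries is not acyclic.

\begin{proposition}\label{prop-short}
Given a non-empty set $U$ of vertices, in time $(p\abs{U}/\epsilon)^{O(g)}$ we can find either
\begin{enumerate}
\item a set $U'\subseteq U$ with $\abs{U'}\geq\abs{U}/2$ such that $(U')^g$ contains at most $g2^{-p}\abs{U}^g$ cyclic tuples, or
\item a list of subsets of $U$ which includes an increment for every non-empty acyclic $S\subseteq U$.
\end{enumerate}
\end{proposition}
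\begin{proof}
We apply Lemma~\ref{lem-relax}, with $R=g\abs{U}^g$, in the space of sequences of symmetric functions $X_j:U^j\to\bbr$ for $1\leq j\leq g$. Put $X_0=1$. The constraints are
\[X_j\geq 0,\qquad \bbe X_1\geq 1,\qquad X_g\leq 0\textrm{ on cyclic tuples},\]
and that $\mathcal{M}(X_j,X_{2j})$ be positive semidefinite for $1\leq j\leq g/2$, where $X_{2j}$ is viewed as a matrix on $U^j$. The tests are
\[[X_{j+1}(x,\cdot)]_Z-(1+\epsilon)X_j(x)\qquad(0\leq j<g,\ x\in U^j,\ \emptyset\neq Z\subseteq U).\]

If $S$ is non-empty and acyclic, then the point given by $X_j=\mu_S^{\otimes j}$ has length at most $R$ and satisfies the constraints. A test can be positive there only if its set $Z$ is an increment for $S$. So if Lemma~\ref{lem-relax} produces a list, then the sets appearing in its tests satisfy (2).

Otherwise we have a point at which all the functions are at most $2\epsilon$. By Lemma~\ref{lem-weak},
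\[\norm{X_{j+1}(x,\cdot)}_r\leq(1+\epsilon)^2\abs{X_j(x)}+12\epsilon\]
for every $x$. Taking the $L^r$ norm in $x$ and using induction, we get $\norm{X_j}_r\leq 1+O(j\epsilon)$ for $j\leq g$. In particular $\norm{X_1-1}_2^2\ll\epsilon$.

For $0\leq i\leq\log g$ let $\eta_i=600^i\epsilon^{1/3}$. Since $600^i\leq g^{10}$, our choice of $\epsilon$ ensures that $\eta_i<10^{-3}$, and that $\norm{X_j}_r\leq 1+\eta_0$ for all $j$. By Chebyshev's inequality the set $U'=\{x:X_1(x)\geq 1-\eta_0\}$ contains at least half of $U$.

Let $b_i$ be the proportion of tuples in $U^{2^i}$ which have all their entries in $U'$ and satisfy $X_{2^i}<1-\eta_i$. Then $b_0=0$. Cutting a tuple into two halves, and applying Lemma~\ref{lem-unb} with $\Omega=U^{2^i}$ and $\eta=\eta_i$, we see that
\[b_{i+1}\leq 2b_i+2^{-p}.\]
Hence $b_{\log g}\leq g2^{-p}$. Every cyclic tuple has $X_g\leq 2\epsilon$, so (1) follows.
\end{proof}

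The long cycles are dealt with by the following lemma.

\begin{lemma}\label{lem-ball}
Let $k\geq 1$ be an integer with $2^k\geq 3\log m$. In a digraph on $m$ vertices with no directed cycle of length at most $2k$, an acyclic set of size at least $\sqrt m$ can be found in polynomial time.
\end{lemma}
\begin{proof}
We fix $k$ and use induction on $m$, the case $m=1$ being clear. Let $V$ be the vertex set and let $z\in V$. The vertices reachable from $z$ in at most $k$ steps, and those from which $z$ is reachable in at most $k$ steps, have only $z$ in common. After reversing all arcs if necessary, we may assume that there are at most $(m+1)/2\leq 3m/4$ of the former.

Let $B_i$ be the set of vertices reachable from $z$ in at most $i$ steps, and let $b_i=\abs{B_i}/m$. If $b_i<b_{i+1}^2$ for all $i<k$, then
\[1/m=b_0<(3/4)^{2^k}<1/m,\]
which is absurd. So $b_i\geq b_{i+1}^2$ for some $i<k$. The sets $B_i$ and $V\setminus B_{i+1}$ are disjoint and non-empty, and there are no arcs from the first to the second. The union of the acyclic sets found in them by induction is therefore acyclic, and has size at least
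\[\big(\sqrt{b_i}+\sqrt{1-b_{i+1}}\big)\sqrt m\geq\big(b_{i+1}+1-b_{i+1}\big)\sqrt m=\sqrt m.\]
Since the recursion is into disjoint sets, it makes $O(m)$ calls in all.
\end{proof}

\section{Deduction of Theorems~\ref{th-sparse}, \ref{th-main} and \ref{th-dense}}\label{sec-deduce}

\subsection{The approximation ratio}

\begin{proof}[Proof of Theorem~\ref{th-sparse}]
Take $\epsilon$ as in Section~\ref{sec-split} and $p=6t+6$, so that $\ell\ll t$. For integers $s\geq 0$ and $0\leq j\leq t$ with $s+4j\leq 5t$, we define a procedure $\Find(U,s,j)$ which either fails or returns an acyclic subset of $U$ of size exactly $2^j$. It fails if $U$ is empty. Otherwise, if $j=0$, it returns any vertex. If $j\geq 1$ it makes $Q$ independent trials, where $Q$ is chosen below, and returns the result of any trial that succeeds. A trial begins by applying Proposition~\ref{prop-split} to $U$.
\begin{itemize}
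\item If this gives a set $Z$, and $s\geq 1$, we call $\Find(Z,s-1,j)$.
\item If it gives a sparse pair $(A,B)$, we call $\Find(B,s+4,j-1)$ to obtain a set $F$. Let $A_1$ be $A$ with $F$ and all out-neighbours of $F$ removed. We call $\Find(A_1,s+4,j-1)$ to obtain $F_1$, and the result is $F_1\cup F$.
\end{itemize}
In any other case, or if a call fails, the trial fails. The sets $F_1$ and $F$ are disjoint and there are no arcs from $F$ to $F_1$, so their union is indeed acyclic of size $2^j$.

Every call lowers $s+5j$ by one. We prove by induction on this quantity that $\Find(U,s,j)$ succeeds with probability at least $1/2$ whenever
\begin{equation}\label{eq-inv}
\alpha(U)\geq 2^{-s}\qquad\textrm{and}\qquad\Phi(U)\geq 2^{4j\ell}.
\end{equation}
We may assume that $j\geq 1$, in which case $a(U)\geq\Phi(U)\geq 2$. As $\alpha(U)\geq 2^{-5t}$, each trial has probability at least $2^{-O(t)}$ of reaching one of the two conclusions of Proposition~\ref{prop-split}.

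In the first case $1\geq\alpha(Z)\geq 2^{1-s}$, so $s\geq 1$, and $(Z,s-1,j)$ satisfies \eqref{eq-inv}. In the second case $(B,s+4,j-1)$ satisfies \eqref{eq-inv}. Whichever set $F$ is found, sparseness and the bound $s\leq 5t-4$ give
\[\abs{A\setminus A_1}\leq 2^{t-1}2^{-6t}\abs{A}\leq 2^{-s-4}\abs{A}\leq\tfrac12a(A).\]
Hence $\alpha(A_1)\geq\alpha(U)/12$ and $\Phi(A_1)\geq 12^{-\ell}\Phi(U)$, so $(A_1,s+4,j-1)$ also satisfies \eqref{eq-inv}. In either case the trial goes on to succeed with probability at least $1/4$. A suitable $Q=2^{O(t)}$ now completes the induction.

We run $\Find(V,t,t)$, where $V$ is the whole vertex set. Since $\Phi(V)\geq 2^{-t\ell}n$, condition \eqref{eq-inv} holds provided $n\geq 2^{5t\ell}$, which is true if $C$ is large enough. The recursion has depth at most $6t$, so the number of calls is at most $(2Q)^{6t+1}=2^{O(t^2)}=n^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
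We may assume that $n$ is large. Let $C$ be the constant of Theorem~\ref{th-sparse}, and let $t=\lfloor\sqrt{(\log n)/(2C)}\rfloor$. By repetition, we arrange that the algorithm of that theorem fails with probability at most $1/n^2$ whenever its hypotheses hold.

To find an acyclic set, we run this algorithm and return a single vertex if it fails. If the optimum is at least $2^{-t}n$ we obtain $2^t$ vertices with high probability. Otherwise one vertex is enough. In both cases the ratio is at most $n/2^t$.

To find a partition, we repeatedly use the algorithm to remove an acyclic set of size $2^t$, stopping when it fails or when fewer than $\sqrt n$ vertices remain. The remaining vertices become singletons. If the dichromatic number exceeds $2^t$, then any partition has ratio at most $n/2^t$. If not, then $\alpha(U)\geq 2^{-t}$ for every $U$. With high probability no call fails, and we use at most $n/2^t+\sqrt n$ sets.
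\end{proof}

\subsection{Acyclic sets of almost polynomial size}

\begin{proof}[Proof of Theorem~\ref{th-dense}]
Let $g$ be the least power of two which is at least $2\log\log n+4$, take $\epsilon$ as in Section~\ref{sec-cycles}, and let
\[h=\left\lfloor\frac{\log n}{t^2g^{63}}\right\rfloor.\]
We will find an acyclic set of size at least $2^{h/2}$, which is enough when $n$ is large. We may assume that $h\geq 1$. Put $p=g(h+3)$ and $n_0=2^{(t+1)\ell}$. Then $\ell\ll g^{31}h$, so $n_0\leq n$. Divide the vertices into blocks of size between $n_0$ and $2n_0$. At least one block contains an acyclic set $S$ of density at least $2^{-t}$.

Apply Proposition~\ref{prop-short} to each block. Whenever it produces a list, apply it again to every set on that list, down to depth $t/\epsilon$. The total time is at most
\[n\,(2pn_0/\epsilon)^{O(gt/\epsilon)}\leq n\,2^{O(t^2g^{62}h)}=n^{O(1)}.\]
Start from the block containing $S$, and always follow an increment for the part of $S$ in the current set. By \eqref{eq-inc} the density of $S$ grows by a factor of more than $1+\epsilon$ at each step. Since $(1+\epsilon)^{t/\epsilon}\geq 2^t$, we arrive within the permitted depth at a set $U$ for which Proposition~\ref{prop-short} produces a set $U'$ as in its first alternative. The second part of \eqref{eq-inc} gives
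\[\abs{U'}\geq\tfrac12\abs{U}\geq 2^{-t\ell-1}n_0\geq 2^{2h+1}.\]

Choose $m=2^h$ vertices of $U'$ independently and uniformly at random. They are distinct with probability at least $3/4$. A uniformly random tuple from $U'$ of length at most $g$ is cyclic with probability at most $g2^{g-p}\leq 4^g2^{-p}$. The probability that our vertices contain a directed cycle of length at most $g$ is therefore at most
\[m^g4^g2^{-p}=2^{-g}\leq 1/4.\]
So with probability at least $1/2$ we have $m$ distinct vertices with no such cycle. Since $2^{g/2}\geq 4\log n$, Lemma~\ref{lem-ball} finds among them an acyclic set of size at least $2^{h/2}$. The algorithm takes such a sample from every set $U'$ that it produces, and returns the largest acyclic set found.
\end{proof}

\appendix

\section{The relaxation method}\label{app-relax}

\begin{proof}[Proof of Lemma~\ref{lem-relax}]
Let $Y_1=0$. At step $j$ we query $Y_j$. If the oracle returns no function then (1) holds. Otherwise it returns $\Lambda_j$ with $\Lambda_j(Y_j)\geq\epsilon$, and we put $Y_{j+1}=Y_j-\frac{\epsilon}{9}\nabla\Lambda_j$. Writing $\abs{\cdot}$ for Euclidean length, for any $Y^*$ we have
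\begin{align*}
\abs{Y_{j+1}-Y^*}^2&\leq\abs{Y_j-Y^*}^2-\tfrac{2\epsilon}{9}\big(\Lambda_j(Y_j)-\Lambda_j(Y^*)\big)+\tfrac{\epsilon^2}{9}\\
&\leq\abs{Y_j-Y^*}^2-\tfrac{2\epsilon}{9}\big(\tfrac{\epsilon}{2}-\Lambda_j(Y^*)\big).
\end{align*}
If this continues for $J$ steps and $\abs{Y^*}\leq R$, then summing over $j$ gives
\[\bbe_j\Lambda_j(Y^*)\geq\frac{\epsilon}{2}-\frac{9R^2}{2\epsilon J}\geq\frac{\epsilon}{4}.\qedhere\]
\end{proof}

In both of our applications the oracle runs in time polynomial in $J$, $p$, and the dimension. The constraints on entries and means are checked directly. The semidefinite constraints are checked by approximating a least eigenvector. The largest test is found by sorting. For the second test in \eqref{eq-tests}, we take the best $Z_x$ for each $x$ and let $\Gamma$ be the set where the summand is positive.

Only rational arithmetic is needed. All the points queried have length at most $J$. We may therefore round the eigenvectors towards zero, and round the factors $(\abs{Z}/\abs{A})^{1/\ell}$ down, to polynomially many binary places, changing no value by more than $\epsilon/4$. This is absorbed by the gap between $\epsilon$ and $2\epsilon$ in the definition of the oracle. A rounded eigenvector still gives one of the constraints. A rounded test is no larger than the exact test at any point with non-negative entries, and these are the only points $Y^*$ to which we apply conclusion (2).

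\end{document}
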